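\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\fE}{\mathcal{E}}
\newcommand{\fN}{\mathcal{N}}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Restriction to cones of arbitrary signature]{Fourier restriction to cones of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Fourier restriction conjecture, including the scaling line, for every smooth conical hypersurface in $\R^4$ with two nonvanishing principal curvatures. For quadratic cones of any signature in $\R^n$, $n\geq5$, we prove all of the conjectured $L^p\to L^q$ extension estimates with $q>2(n+2)/n$. The proofs use neither wave packets nor bilinear restriction theorems.
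\end{abstract}
\maketitle

\section{Introduction}

This article concerns Fourier restriction to the conical hypersurfaces
\begin{align*}
\Gamma:=\big\{\big(\zeta,\sigma,\sigma\phi(\zeta/\sigma)\big):\zeta\in[-1,1]^d,~\sigma\in[1,2]\big\}
\end{align*}
in $\R^n$, where $d:=n-2\geq2$, the real function $\phi$ is smooth near $[-1,1]^d$, and $\det D^2\phi$ does not vanish. Any compact piece of a smooth cone with $d$ nonvanishing principal curvatures is covered by finitely many linear images of such hypersurfaces. The extension operator
\begin{align*}
\fE f(x):=\iint_{[-1,1]^d\times[1,2]}e^{ix\cdot(\zeta,\sigma,\sigma\phi(\zeta/\sigma))}f(\zeta,\sigma)\,d\zeta\,d\sigma
\end{align*}
can be of strong type $(p,q)$ only if
\begin{align}\label{conj}
q>\frac{2(n-1)}{n-2}\qquad\text{and}\qquad q\geq\frac{n}{n-2}\,p'
\end{align}
(see \cite{TaoSurvey}), and the restriction conjecture asserts that these conditions suffice. Equality in the second condition defines the \emph{scaling line}.

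In $\R^4$, Wolff \cite{Wolff} proved the conjecture for the light cone. For $\phi(\theta)=\theta_1\theta_2$, Lee \cite{Lee} proved it away from the scaling line, and Bruce \cite{Bruce} supplied the scaling line by adapting an argument of Stovall \cite{Stovall}. Our main result removes every assumption on the form of $\phi$.

\begin{theorem}\label{thm1}
Let $n=4$, and let $\phi$ be any smooth function with $\det D^2\phi\neq0$. Then $\fE$ is of strong type $(p,q)$ if and only if $q>3$ and $q\geq2p'$.
\end{theorem}

The new case is $\det D^2\phi<0$. There, the best earlier estimates known to us come from surfaces in $\R^3$ by slicing \cite{Nicola}. The theorem of Guo, Liu, and Xi \cite{GLX} gives $q>22/7$ and $q>2p'$. Craig and Stovall \cite{CS} reach the scaling line for $q>22/7$ when the graph of $\phi$ is, in each null direction, ruled or (nearly) of finite type; this includes analytic $\phi$. For general smooth $\phi$, we know of no earlier estimate on the scaling line beyond Greenleaf's range $q\geq4$ \cite{Greenleaf}.

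In higher dimensions, we show that the range Wolff obtained for the light cone is valid for every signature.

\begin{theorem}\label{thm2}
Let $n\geq5$, and let $\phi$ be any nondegenerate quadratic form. Then $\fE$ is of strong type $(p,q)$ whenever $q>\frac{2(n+2)}{n}$ and $q\geq\frac n{n-2}p'$.
\end{theorem}

For definite $\phi$, more is known \cite{OW}, and OpenAI has recently announced the restriction conjecture for elliptic cross sections (see \cite{OAI} for surfaces in $\R^3$ and \cite[\S1.1]{Wang} for paraboloids in all dimensions). For indefinite $\phi$, slicing transfers to $\Gamma$ the $L^q\to L^q$ estimates of Barron \cite{Barron}, Hickman and Iliopoulou \cite{HI}, and Li \cite{Li} for hyperbolic paraboloids. Theorem \ref{thm2} improves on these when the numbers of positive and negative eigenvalues of $\phi$ differ by at most two. If the numbers are equal, the previous threshold was the Stein--Tomas exponent $\frac{2n}{n-2}$; if they differ by one, it was $\frac{2(n+1)}{n-1}$. For every indefinite $\phi$, the estimates on the scaling line with $q<\frac{2n}{n-2}$ appear to be new. Unlike Theorem \ref{thm1}, Theorem \ref{thm2} falls short of \eqref{conj}. For the indefinite cone in $\R^5$, it lowers the threshold from $3$ to $14/5$, while the conjectured value is $8/3$.

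\medskip
\noindent{\bf Terminology and notation.} We write $A\lesssim B$ or $A=O(B)$ if $A\leq CB$ with $C$ depending only on $n$, $\phi$, and any exponents in the statement. We set $\jp{z}:=(1+|z|^2)^{1/2}$, and $B_r$ is the closed ball of radius $r$ about the origin of $\R^d$. Points of $\R^n$ are written $x=(y,v,t)$ with $y\in\R^d$. The letter $R$ always denotes one of $1,2,4,\dots$. We fix smooth cutoffs with values in $[0,1]$: the function $a_r$ equals $1$ on $B_r$ and is supported in $B_{r+1}$, and the even function $b$ equals $1$ on $[1,2]$ and is supported in $\{\frac12\leq|\sigma|\leq4\}$.

\medskip
\noindent{\bf Outline of the proof.} Both theorems follow from an estimate at the endpoint $q=2+4/n$ in which the loss is logarithmic and scale invariant.

\begin{theorem}\label{thm3}
Let $n$ and $\phi$ be as in Theorem \ref{thm1} or Theorem \ref{thm2}. If $|f|\leq\chi_\Omega$ with $|\Omega|>0$, and $M\geq1$, then
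\begin{align}\label{weak}
\big|\{|\fE f|>|\Omega|/M\}\big|\lesssim M^{2+\frac4n}\log^2(2+M)\,|\Omega|^{-\frac n{n-2}}.
\end{align}
\end{theorem}

In Section \ref{sec2}, we apply the $TT^*$ argument of Tomas \cite{Tomas} to a level set $X$ and discard the oscillation of the kernel. The kernel is concentrated on the dual cone, so what remains is to count the pairs of points of $X$ whose difference lies near that cone. Since $|\fE f|$ is large on $X$, the count is controlled by an integral of $|\fE f|^2$. In Section \ref{sec3}, where $n=4$, we compute that integral on the Fourier side and replace $f$ by $\chi_\Omega$. No anisotropic rescaling is involved, which is why no finite type hypothesis is needed. In Section \ref{sec4}, where $\phi$ is quadratic, we use instead two trace inequalities. Section \ref{sec5} assembles the proofs.

Several ideas here have precedents. Counting pairs on the dual cone is familiar from restriction theory over finite fields \cite{MT,KLP}, and energy estimates on light cones are central to Tao's endpoint bilinear theorem \cite{TaoEnd}. Lemma \ref{lemosc} combines H\"ormander's $L^2$ argument \cite{Hormander} with a dispersive bound, as in the usual proof of Strichartz estimates. The only results we take from the literature are stationary phase \cite[Ch.~VIII]{Stein}, the Marcinkiewicz interpolation theorem \cite[Ch.~V]{SW}, and the necessity of \eqref{conj}.

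\section{Level sets and the dual cone}\label{sec2}

In this section, we normalize $\phi$ and reduce Theorem \ref{thm3} to a counting problem. After the substitution $\zeta=\sigma\theta$, whose Jacobian is comparable to $1$, we may work with
\begin{align*}
Ef(x):=\int_1^2\!\!\int e^{i\sigma x\cdot\gamma(\theta)}f(\theta,\sigma)\,d\theta\,d\sigma,\qquad\gamma(\theta):=(\theta,1,\phi(\theta)).
\end{align*}
Put $\lambda:=|\Omega|/M$. For fixed $\lambda$, the right-hand side of \eqref{weak} increases with $|\Omega|$, and it changes by a bounded factor if $\lambda$ or $|\Omega|$ does. We may therefore confine $\theta$ to a small neighborhood of an arbitrary point $\theta_0$. Choose a matrix $S$ so that $A:=S^TD^2\phi(\theta_0)S$ is diagonal with entries $\pm1$, and let $Q(\theta):=\frac12\theta\cdot A\theta$. Up to a linear change of $x$, the substitution $\theta\mapsto\theta_0+\delta S\theta$ replaces $\phi$ by
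\begin{align*}
\delta^{-2}\big(\phi(\theta_0+\delta S\theta)-\phi(\theta_0)-\delta\nabla\phi(\theta_0)\cdot S\theta\big),
\end{align*}
which tends to $Q$ in $C^3(B_2)$ as $\delta\to0$. Cutting off the error outside $B_1$, we may assume that
\begin{align}\label{normal}
\Omega\subseteq B_1\times[1,2],\qquad\phi=Q+\psi,\qquad\psi\in C_c^\infty(\R^d),\qquad\|\psi\|_{C^3}\leq\varepsilon_0,
\end{align}
where $\varepsilon_0$ is a small absolute constant, and $\psi=0$ if $n\geq5$.

Now $\nabla\phi$ is a diffeomorphism of $\R^d$. Let $\phi^*$ be the Legendre transform, given by $\phi^*(\nabla\phi(\theta))=\theta\cdot\nabla\phi(\theta)-\phi(\theta)$. Then $\nabla\phi^*=(\nabla\phi)^{-1}$, $\phi^{**}=\phi$, and $Q^*=Q$. We will use the following standard bound twice.

\begin{lemma}\label{lemsp}
Let $\Phi\in\{\phi,\phi^*\}$, let $a\in C^\infty(\R^d)$ be supported in $B_r$, let $\beta\in C_c^\infty(\R\setminus\{0\})$, and set
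\begin{align*}
I(y,v,t):=\iint e^{i\sigma(y\cdot\theta+v+t\Phi(\theta))}a(\theta)\beta(\sigma)\,d\theta\,d\sigma.
\end{align*}
For every $N$, with a constant depending also on $a$ and $\beta$,
\begin{align*}
|I(x)|\lesssim\jp{x}^{-N}+\chi_{\{|t|\geq1,\ |y|\leq(r+2)|t|\}}\,|t|^{-\frac d2}\jp{v-t\Phi^*(-y/t)}^{-N}.
\end{align*}
\end{lemma}

\begin{proof}
We have $|\nabla\Phi|\leq r+1$ on $B_r$. If $|y|>(r+2)|t|$, integration by parts in $\theta$ gives $O(\jp{y}^{-N})$. If $|v|$ is much larger than $1+|y|+|t|$, integration by parts in $\sigma$ gives $O(|v|^{-N})$. These bounds suffice unless $|t|\geq1$ and $|y|\leq(r+2)|t|$. In that case, let $\nu:=-y/t$. The function $\Phi(\theta)-\nu\cdot\theta$ has a single critical point, which is nondegenerate, with critical value $-\Phi^*(\nu)$. By stationary phase,
\begin{align*}
I(x)=\int e^{i\sigma(v-t\Phi^*(\nu))}m(\sigma t,\nu)\beta(\sigma)\,d\sigma,\qquad|\partial_\mu^km(\mu,\nu)|\lesssim|\mu|^{-\frac d2-k},
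\end{align*}
and we integrate by parts in $\sigma$.
\end{proof}

For the rest of the article, we fix $f$ with $|f|\leq\chi_\Omega$, write $u:=Ef$, and let $X$ be a bounded measurable subset of $\{|u|>\lambda\}$. Define
\begin{align*}
W_R(y,v,t):=\frac{b(t/R)\,a_4(-y/t)}{\jp{v-t\phi^*(-y/t)}^{2}},\qquad\fN_R:=\iint_{X\times X}W_R(x-x')\,dx\,dx'.
\end{align*}
The weight $W_R$ is even and integrable, and $0\leq W_R\leq1$. It is adapted to the unit neighborhood of the dual cone at distance about $R$ from the vertex.

\begin{proposition}\label{proptt}
For every $L\geq|\Omega|^{-2/d}$,
\begin{align*}
\lambda^2|X|^2\lesssim|\Omega|\bigg(L|X|+\sum_{R\geq L}R^{-\frac d2}\fN_R\bigg).
\end{align*}
\end{proposition}

\begin{proof}
Since $|\Omega|\lesssim1$, we may assume that $L\in\{1,2,4,\dots\}$. Let $h:=\chi_X\bar u/|u|$ and
\begin{align*}
K(x):=\iint e^{i\sigma x\cdot\gamma(\theta)}a_1(\theta)b(\sigma)\,d\theta\,d\sigma.
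\end{align*}
Because $\lambda|X|\leq\int uh$, the Cauchy--Schwarz inequality in $(\theta,\sigma)$ gives
\begin{align*}
\lambda^2|X|^2\leq|\Omega|\iint K(x-x')h(x)\overline{h(x')}\,dx\,dx'.
\end{align*}
The Fourier transform of $K(\cdot,\cdot,t)$ on $\R^{d+1}$ is bounded uniformly in $t$. Hence convolution with $K\chi_{\{|t|<L\}}$ has norm $O(L)$ on $L^2(\R^n)$, and this part of $K$ contributes $O(L|X|)$ to the integral. By Lemma \ref{lemsp},
\begin{align*}
|K|\chi_{\{|t|\geq L\}}\lesssim\jp{x}^{-n-1}+\sum_{R\geq L}R^{-\frac d2}W_R,
\end{align*}
and the first term on the right contributes $O(|X|)$.
\end{proof}

\section{An interaction estimate in four dimensions}\label{sec3}

Throughout this section, $n=4$ and $d=2$. Since $\chi_X\leq\lambda^{-2}|u|^2$, the following proposition bounds $\fN_R$.

\begin{proposition}\label{prop4}
For every $R$,
\begin{align*}
R^{-1}\iint W_R(x-x')|u(x)|^2|u(x')|^2\,dx\,dx'\lesssim|\Omega|\log^3(2+R|\Omega|).
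\end{align*}
\end{proposition}

The frequencies of $|u|^2$ are the differences $(\zeta,s,\tau)=(\sigma+s)\gamma(\theta')-\sigma\gamma(\theta)$. Solving for $\theta'$, we find that $\tau=P(\theta,\zeta)$, where
\begin{align*}
P(\theta,\zeta):=(\sigma+s)\,\phi\Big(\frac{\sigma\theta+\zeta}{\sigma+s}\Big)-\sigma\phi(\theta).
\end{align*}
For the next two lemmas, we fix $\sigma$ and $s\neq0$ with $\sigma,\sigma+s\in[1,2]$; all constants are uniform in these parameters. Let $\Omega_\sigma:=\{\theta:(\theta,\sigma)\in\Omega\}$ and $\omega=\omega(\sigma):=|\Omega_\sigma|$, which we may take to be positive. Set
\begin{gather*}
\Delta(\theta,\eta):=s^{-1}P(\theta,s\eta)-\phi(\eta),\\
G(\zeta,t):=\int_{\Omega_\sigma}e^{itP(\theta,\zeta)}\,d\theta,\qquad U(\eta,t):=\int_{\Omega_\sigma}e^{it\Delta(\theta,\eta)}\,d\theta.
\end{gather*}

\begin{lemma}\label{lemosc}
For all $t$ and $t'$,
\begin{gather}
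\int_{B_8}|G(\zeta,t)|^2\,d\zeta\lesssim\frac{\omega}{t^2},\label{energy}\\
\bigg|\int U(\eta,t)\overline{U(\eta,t')}\,a_7(\eta)\,d\eta\bigg|\lesssim\min\Big\{\frac{\omega}{|tt'|},\frac{\omega^2}{|t-t'|}\Big\}.\label{disp}
\end{gather}
\end{lemma}

\begin{proof}
We have $\nabla_\zeta P=\nabla\phi(\frac{\sigma\theta+\zeta}{\sigma+s})$. By \eqref{normal}, the $\zeta$-gradient of $P(\theta,\zeta)-P(\theta',\zeta)$ has size comparable to $|\theta-\theta'|$, and its derivatives are $O(|\theta-\theta'|)$. Integration by parts gives
\begin{align*}
\bigg|\int e^{it(P(\theta,\zeta)-P(\theta',\zeta))}a_8(\zeta)\,d\zeta\bigg|\lesssim\jp{t(\theta-\theta')}^{-3},
\end{align*}
and integrating over $\theta,\theta'\in\Omega_\sigma$ proves \eqref{energy}. Since $|U(\eta,t)|=|G(s\eta,t/s)|$ and $|s|\leq1$, it follows that $\int|U(\eta,t)|^2a_7(\eta)\,d\eta\lesssim\omega/t^2$. The first bound in \eqref{disp} now follows by the Cauchy--Schwarz inequality.

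For the second bound, fix $\theta,\theta'\in B_1$ and put
\begin{align*}
\Psi(\eta):=t\Delta(\theta,\eta)-t'\Delta(\theta',\eta),\qquad\mu:=|t-t'|,\qquad\mu':=|t'||\theta-\theta'|.
\end{align*}
It suffices to show that $|\int e^{i\Psi}a_7|\lesssim\mu^{-1}$. With $\alpha:=\sigma/(\sigma+s)\in[\frac12,2]$, we compute
\begin{align*}
\nabla_\eta\Delta(\theta,\eta)=\nabla\phi(\eta+\alpha(\theta-\eta))-\nabla\phi(\eta)=\alpha A(\theta-\eta)+e(\theta,\eta).
\end{align*}
Here $\|e\|_{C^2}$ is at most an absolute multiple of $\varepsilon_0$, and all derivatives of $e$ are $O(1)$. Write
\begin{align*}
\nabla\Psi=(t-t')\nabla_\eta\Delta(\theta,\eta)+t'\big(\nabla_\eta\Delta(\theta,\eta)-\nabla_\eta\Delta(\theta',\eta)\big).
\end{align*}
On $B_8$, we see that $\nabla\Psi$ and its derivatives are $O(\mu+\mu')$ and that $|\nabla\Psi|\geq\mu'/4-20\mu$. If $\mu'\geq100\mu$, then $|\nabla\Psi|\geq\mu'/20$, and integration by parts gives the bound $O(1/\mu')=O(1/\mu)$. If $\mu'<100\mu$, then the Hessian of $\Psi/(t-t')$ differs from $-\alpha A$ by at most an absolute multiple of $\varepsilon_0$. For small $\varepsilon_0$, stationary phase in two dimensions again gives $O(1/\mu)$.
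\end{proof}

By \eqref{energy} and the bound $|G|\leq\omega$, the function $G$ lies in $L^2(B_8\times\R)$. Thus, for almost every $\zeta\in B_8$, the image of Lebesgue measure on $\Omega_\sigma$ under $P(\cdot,\zeta)$ has a density $g_{\sigma,s}(\zeta,\cdot)\geq0$ in $L^2(\R)$, and $G(\zeta,t)=\int e^{it\tau}g_{\sigma,s}(\zeta,\tau)\,d\tau$. Let $\Theta(\ell):=\ell^{1/2}$ for $\ell\leq1$ and $\Theta(\ell):=\log^2(2+\ell)$ for $\ell>1$.

\begin{lemma}\label{lemg}
For $0<r\leq8$ and every $R$,
\begin{gather}
\int_{B_r}\int g_{\sigma,s}(\zeta,\tau)^2\,d\tau\,d\zeta\lesssim r\omega,\label{ball}\\
\int_{B_{7|s|}}\int\frac{R\,g_{\sigma,s}(\zeta,\tau)^2}{\jp{R(\tau-s\phi(\zeta/s))}^2}\,d\tau\,d\zeta\lesssim\omega\,\Theta(R|s|\omega).\label{cone}
\end{gather}
\end{lemma}

\begin{proof}
By Plancherel's theorem and \eqref{energy}, the left-hand side of \eqref{ball} is at most a constant times
\begin{align*}
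\int\min\{r^2\omega^2,t^{-2}\omega\}\,dt\lesssim r\omega^{\frac32}\lesssim r\omega.
\end{align*}

For \eqref{cone}, let $T:=R|s|$ and $\varrho(\eta,\kappa):=|s|\,g_{\sigma,s}(s\eta,s\phi(\eta)+s\kappa)$, so that $U(\eta,t)=\int e^{it\kappa}\varrho(\eta,\kappa)\,d\kappa$. Substitute $\zeta=s\eta$ and $\tau=s\phi(\eta)+s\kappa$. Since $T\jp{T\kappa}^{-2}=\frac12\int e^{-|h|/T}e^{ih\kappa}\,dh$, Plancherel's theorem bounds the left-hand side of \eqref{cone} by
\begin{align*}
\iint\frac{T\varrho(\eta,\kappa)^2}{\jp{T\kappa}^2}a_7(\eta)\,d\kappa\,d\eta=\frac1{4\pi}\iint e^{-|h|/T}\int U(\eta,t+h)\overline{U(\eta,t)}\,a_7(\eta)\,d\eta\,dt\,dh.
\end{align*}
The last integral converges absolutely because $U\in L^2(B_8\times\R)$. Applying \eqref{disp} and rescaling $t$ and $h$ by $\omega$, we bound it by a constant times
\begin{align*}
\omega\int e^{-|h|/(T\omega)}k(h)\,dh,\qquad k(h):=\int\min\Big\{\frac1{|t(t+h)|},\frac1{|h|}\Big\}\,dt.
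\end{align*}
If $|h|\leq1$, then splitting at $|t|=2|h|^{1/2}$ shows that $k(h)\lesssim|h|^{-1/2}$. If $|h|>1$, then using the second entry of the minimum within distance $1$ of $0$ and $-h$, and the first entry elsewhere, shows that $k(h)\lesssim|h|^{-1}\log(2+|h|)$. Hence $\int e^{-|h|/\ell}k(h)\,dh\lesssim\Theta(\ell)$ for all $\ell>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4}]
\emph{Step 1.} We estimate $\widehat W_R(\zeta,s,\tau):=\int e^{-ix\cdot(\zeta,s,\tau)}W_R(x)\,dx$. Substituting $y=-t\nu$ and $v=\rho+t\phi^*(\nu)$, integrating in $\rho$, and then setting $t=-R\sigma$, we get
\begin{align*}
\widehat W_R(\zeta,s,\tau)=\pi e^{-|s|}R^3\iint e^{i\sigma(-R\zeta\cdot\nu+R\tau+Rs\phi^*(\nu))}a_4(\nu)\,\sigma^2b(\sigma)\,d\nu\,d\sigma.
\end{align*}
Lemma \ref{lemsp}, with $\Phi=\phi^*$ and $r=5$, yields $R^{-1}|\widehat W_R|\lesssim V$, where
\begin{align*}
V(\zeta,s,\tau):=\frac{R^2}{\jp{R(\zeta,s)}^{3}}+\frac{\chi_{\{|\zeta|\leq7|s|\}}}{|s|}\cdot\frac{R}{\jp{R(\tau-s\phi(\zeta/s))}^{2}}.
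\end{align*}

\emph{Step 2.} We have $|u(x)|^2=\int e^{ix\cdot\xi}\,dm(\xi)$, where $m$ is the image of the measure $f(\theta',\sigma')\overline{f(\theta,\sigma)}\,d\theta'd\sigma'd\theta\,d\sigma$ under the map $\sigma'\gamma(\theta')-\sigma\gamma(\theta)$. This measure is supported in $Z:=B_4\times[-1,1]\times\R$. Change variables from $(\theta',\sigma')$ to $(\zeta,s)=(\sigma'\theta'-\sigma\theta,\sigma'-\sigma)$; then $d\theta'd\sigma'=(\sigma')^{-2}d\zeta\,ds$. Since $|f(\theta',\sigma')|\leq1$ and $|f(\theta,\sigma)|\leq\chi_\Omega(\theta,\sigma)$, we find that $m$ has a density $g$ satisfying
\begin{align*}
|g(\zeta,s,\tau)|\leq\chi_Z\int_1^2g_{\sigma,s}(\zeta,\tau)\,d\sigma,
\end{align*}
where $g_{\sigma,s}:=0$ if $\sigma+s\notin[1,2]$. In particular, $g\in L^2$ by \eqref{ball}. Denote by $J$ the quantity to be estimated. By Plancherel's theorem and Minkowski's inequality,
\begin{align}\label{mink}
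J^{\frac12}\lesssim\bigg(\int V|g|^2\bigg)^{\frac12}\leq\int_1^2\bigg(\int_ZV(\zeta,s,\tau)\,g_{\sigma,s}(\zeta,\tau)^2\,d\zeta\,ds\,d\tau\bigg)^{\frac12}d\sigma.
\end{align}

\emph{Step 3.} Fix $\sigma$. By \eqref{ball}, the integral of $g_{\sigma,s}^2$ over $Z\cap\{|(\zeta,s)|\leq r\}$ is $O(r^2\omega)$ for every $r>0$. Taking $r=2^j/R$, we see that the first term of $V$ contributes at most a constant times $\sum_{j\geq0}2^{-j}\omega$ to the inner integral in \eqref{mink}. By \eqref{cone}, the second term contributes at most a constant times
\begin{align*}
\omega\int_0^1\Theta(Rs\omega)\,\frac{ds}s\lesssim\omega\log^3(2+R\omega).
\end{align*}
Finally, let $z(\sigma):=\omega(\sigma)/|\Omega|$, so that $\int_1^2z\,d\sigma=1$. We have
\begin{align*}
\log(2+R\omega)\lesssim\log(2+R|\Omega|)\log(2+z)\quad\text{and}\quad z^{\frac12}\log^{\frac32}(2+z)\lesssim1+z.
\end{align*}
Thus \eqref{mink} gives $J^{1/2}\lesssim|\Omega|^{1/2}\log^{3/2}(2+R|\Omega|)$.
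\end{proof}

\section{Traces on light cones and null hyperplanes}\label{sec4}

Throughout this section, $d\geq3$ and $\phi=Q$. Our goal is the following bound.

\begin{proposition}\label{propn}
For every $R$,
\begin{align*}
\fN_R\lesssim R\Big(|\Omega|^{-1}|X|+\lambda^{-4}|\Omega|^{2-\frac2d}\log^2(2+M)\Big).
\end{align*}
\end{proposition}

We first show that the mass of $u$ on the cone with vertex $x$ is controlled by the plane wave components of $u$, each weighted according to its distance from $x$. Let a tilde denote the transform $\tilde f(\theta,r):=\int e^{i\sigma r}f(\theta,\sigma)\,d\sigma$, so that $u(x)=\int\tilde f(\theta,x\cdot\gamma(\theta))\,d\theta$.

\begin{lemma}\label{lemtrace}
For every $R$ and every $x\in\R^n$,
\begin{align*}
\int W_R(z)|u(x+z)|^2\,dz\lesssim R\iint\frac{|\tilde f(\theta,r)|^2}{\jp{r-x\cdot\gamma(\theta)}}\,dr\,d\theta.
\end{align*}
\end{lemma}

\begin{proof}
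Write $z=(-tA\eta,\rho+tQ(\eta),t)$. Then $dz=|t|^d\,d\eta\,d\rho\,dt$, we have $W_R(z)\leq b(t/R)\jp{\rho}^{-2}$, and $z\cdot\gamma(\theta)=\rho+tQ(\theta-\eta)$. Multiplying $f$ by $e^{i\sigma(x\cdot\gamma(\theta)+\rho)}$ translates $\tilde f(\theta,\cdot)$, and $\int\jp{\rho}^{-2}\jp{r-\rho}^{-1}d\rho\lesssim\jp{r}^{-1}$. It therefore suffices to prove that
\begin{align}\label{trace}
\iint b(t/R)\bigg|\iint e^{i\sigma tQ(\theta-\eta)}f(\theta,\sigma)\,d\theta\,d\sigma\bigg|^2|t|^d\,d\eta\,dt\lesssim R\iint\frac{|\tilde f(\theta,r)|^2}{\jp r}\,dr\,d\theta.
\end{align}
The Fourier transform of $e^{i\mu Q}$ is $|\mu|^{-d/2}e^{-iQ(k)/\mu}$ times a constant depending only on $A$ and the sign of $\mu$. Let $\hat f(k,\sigma)$ be the Fourier transform of $f$ in $\theta$. By Plancherel's theorem in $\eta$, the left-hand side of \eqref{trace} is a constant multiple of
\begin{align*}
R\iint b(t)\bigg|\int e^{-iQ(k)/(R\sigma t)}\sigma^{-\frac d2}\hat f(k,\sigma)\,d\sigma\bigg|^2dt\,dk.
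\end{align*}
Applying Plancherel's theorem in $\theta$ on the right of \eqref{trace}, we are left with the one-dimensional inequality
\begin{align}\label{oned}
\int b(t)|H\varphi(t)|^2\,dt\lesssim\int\frac{|\tilde\varphi(r)|^2}{\jp r}\,dr,\quad H\varphi(t):=\int e^{\frac{ic}{\sigma t}}|\sigma|^{-\frac d2}b(\sigma)\varphi(\sigma)\,d\sigma,
\end{align}
for $\varphi\in L^2(\R)$, uniformly in $c\in\R$.

Split $\varphi=\varphi_1+\varphi_2$, where $\tilde\varphi_1$ is the restriction of $\tilde\varphi$ to $|r|\leq20\jp c$. We have $\int b|H\varphi_1|^2\lesssim\jp{c}^{-1}\|\varphi_1\|_2^2$. This follows from the Cauchy--Schwarz inequality if $|c|\leq1$, and from Plancherel's theorem in the variables $1/\sigma$ and $c/t$ otherwise. Thus $\varphi_1$ gives an acceptable contribution. If $|r|>20\jp c$ and $\sigma,t\in\operatorname{supp}b$, then the $\sigma$-derivative of $\frac c{\sigma t}-r\sigma$ has size at least $|r|/2$. Fourier inversion and integration by parts give $|H\varphi_2(t)|\lesssim\int|\tilde\varphi(r)|\jp r^{-2}dr$, and \eqref{oned} follows by the Cauchy--Schwarz inequality.
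\end{proof}

The weight in Lemma \ref{lemtrace} is concentrated near hyperplanes, on which we have a second trace inequality.

\begin{lemma}\label{lemslab}
For all $\theta_0\in\R^d$, $r\in\R$, and $F\in L^2(B_1\times[1,2])$,
\begin{align*}
\int_{|x\cdot\gamma(\theta_0)-r|\leq1}|EF(x)|^2\,dx\lesssim\iint\frac{|F(\theta,\sigma)|^2}{|Q(\theta-\theta_0)|}\,d\theta\,d\sigma.
\end{align*}
\end{lemma}

\begin{proof}
Let $y':=y+tA\theta_0$, $v':=x\cdot\gamma(\theta_0)$, and $\vartheta:=\theta-\theta_0$. The change of variables $x\mapsto(y',v',t)$ preserves measure, and $x\cdot\gamma(\theta)=v'+y'\cdot\vartheta+tQ(\vartheta)$. The map $(\vartheta,\sigma)\mapsto(\sigma\vartheta,\sigma Q(\vartheta))$ is injective where $Q(\vartheta)\neq0$, because $\sigma=Q(\sigma\vartheta)/(\sigma Q(\vartheta))$ there. Its Jacobian is $\sigma^d|Q(\vartheta)|$. Now apply Plancherel's theorem in $(y',t)$ for each fixed $v'$.
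\end{proof}

To handle the singularity in Lemma \ref{lemslab}, let $w(\theta):=\fH(\theta)$ denote the length of the fiber $\{\sigma:(\theta,\sigma)\in\Omega\}$. Then $0\leq w\leq1$ and $\int w=|\Omega|$.

\begin{lemma}\label{lemsub}
For every $\tau>0$,
\begin{align*}
\iint_{|Q(\theta-\theta')|\leq\tau}w(\theta)w(\theta')\,d\theta\,d\theta'\lesssim\tau|\Omega|^{2-\frac2d}.
\end{align*}
\end{lemma}

\begin{proof}
We have $\chi_{[-\tau,\tau]}(z)\leq\frac{2\tau^2}{\tau^2+z^2}=\tau\int e^{-\tau|t|}e^{itz}\,dt$. Convolution with $e^{itQ}$ has norm $O(|t|^{-d/2})$ on $L^2$, and $\|w\|_2^2\leq|\Omega|$. Hence the left-hand side is at most
\begin{align*}
\tau\int\bigg|\iint e^{itQ(\theta-\theta')}w(\theta)w(\theta')\,d\theta\,d\theta'\bigg|\,dt\lesssim\tau\int\min\{|\Omega|^2,|t|^{-\frac d2}|\Omega|\}\,dt.
\end{align*}
As $d\geq3$, the last integral is $O(|\Omega|^{2-2/d})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propn}]
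We use $\chi_X\leq\lambda^{-2}|u|^2$ in one of the two variables of $\fN_R$. Lemma \ref{lemtrace} and the bound $\int|\tilde f(\theta,r)|^2dr\leq2\pi w(\theta)$ give
\begin{align}\label{NR}
\fN_R\lesssim\lambda^{-2}R\int Y(\theta)w(\theta)\,d\theta,\qquad Y(\theta):=\sup_{r}\int_X\frac{dx}{\jp{r-x\cdot\gamma(\theta)}}.
\end{align}
Let $\tau_0:=M^{-3}|\Omega|^{2/d}$, and define
\begin{align*}
m_1(\theta):=\int_{|Q(\theta'-\theta)|\leq\tau_0}w(\theta')\,d\theta',\qquad m_2(\theta):=\int_{|Q(\theta'-\theta)|>\tau_0}\frac{w(\theta')}{|Q(\theta'-\theta)|}\,d\theta'.
\end{align*}
By Chebyshev's inequality and Lemma \ref{lemsub},
\begin{align}\label{m1}
\int_{\{m_1>\lambda/2\}}w\lesssim\lambda^{-1}\tau_0|\Omega|^{2-\frac2d}=M^{-2}|\Omega|.
\end{align}
To estimate $\int m_2w$, we apply Lemma \ref{lemsub} on each of the $O(\log(2+M))$ dyadic ranges of $|Q(\theta'-\theta)|$ between $\tau_0$ and $|\Omega|^{2/d}$, and we use the trivial bound for larger values. This gives
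\begin{align}\label{m2}
\int m_2w\lesssim|\Omega|^{2-\frac2d}\log(2+M).
\end{align}

Suppose that $m_1(\theta)\leq\lambda/2$, and let $F$ be the restriction of $f$ to the set of $(\theta',\sigma)$ with $|Q(\theta'-\theta)|>\tau_0$. Then $|u-EF|\leq\lambda/2$ everywhere, so $|EF|\geq\lambda/2$ on $X$. By Lemma \ref{lemslab}, each slab $\{|x\cdot\gamma(\theta)-r|\leq1\}$ meets $X$ in measure $O(\lambda^{-2}m_2(\theta))$. Covering the region $|r-x\cdot\gamma(\theta)|\leq M^2$ by such slabs, we obtain
\begin{align*}
Y(\theta)\lesssim M^{-2}|X|+\lambda^{-2}m_2(\theta)\log(2+M).
\end{align*}
If $m_1(\theta)>\lambda/2$, we use only that $Y(\theta)\leq|X|$. Together with \eqref{m1} and \eqref{m2}, these bounds give
\begin{align*}
\int Yw\lesssim M^{-2}|\Omega||X|+\lambda^{-2}|\Omega|^{2-\frac2d}\log^2(2+M).
\end{align*}
We insert this in \eqref{NR} and note that $\lambda^{-2}M^{-2}|\Omega|=|\Omega|^{-1}$.
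\end{proof}

\section{Proofs of the theorems}\label{sec5}

It remains to combine Proposition \ref{proptt} with the bounds on $\fN_R$. Recall that $\lambda=|\Omega|/M$ and that $X$ is an arbitrary bounded measurable subset of $\{|u|>\lambda\}$.

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose first that $n=4$, and take $L:=|\Omega|^{-1}$ in Proposition \ref{proptt}. Since $\fN_R\leq|X|^2$, the terms with $R>CM^2/|\Omega|$ contribute $O(C^{-1}\lambda^2|X|^2)$. For a large constant $C$, they can be absorbed into the left-hand side. There remain $O(\log(2+M))$ values of $R$, and for each of them Proposition \ref{prop4} gives $R^{-1}\fN_R\lesssim\lambda^{-4}|\Omega|\log^3(2+M)$. Hence
\begin{align*}
\lambda^2|X|^2\lesssim|X|+\lambda^{-4}|\Omega|^2\log^4(2+M),
\end{align*}
and so
\begin{align*}
|X|\lesssim\lambda^{-2}+\lambda^{-3}|\Omega|\log^2(2+M)\lesssim M^3\log^2(2+M)\,|\Omega|^{-2}.
\end{align*}

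Now suppose that $n\geq5$, and take $L:=M^{4/n}|\Omega|^{-2/d}$. We have $\sum_{R\geq L}R^{1-d/2}\lesssim L^{1-d/2}\leq L|\Omega|$. Propositions \ref{proptt} and \ref{propn} therefore give
\begin{align*}
\lambda^2|X|^2\lesssim L|\Omega||X|+L^{1-\frac d2}\lambda^{-4}|\Omega|^{3-\frac2d}\log^2(2+M),
\end{align*}
and so
\begin{align*}
|X|&\lesssim\lambda^{-2}L|\Omega|+\lambda^{-3}L^{\frac12-\frac d4}|\Omega|^{\frac32-\frac1d}\log(2+M)\\
&=M^{2+\frac4n}|\Omega|^{-\frac nd}\big(1+\log(2+M)\big).
\end{align*}
In both cases, taking the supremum over $X$ proves \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $2+4/n<q<\infty$, and define $p$ by $q=np'/d$, so that $q/p=q-n/d$. Let $|f|\leq\chi_\Omega$. If $\lambda>|\Omega|$, then $\{|\fE f|>\lambda\}$ is empty. Otherwise, Theorem \ref{thm3} with $M=|\Omega|/\lambda$ gives
\begin{align*}
\lambda^q\big|\{|\fE f|>\lambda\}\big|\lesssim\lambda^qM^q|\Omega|^{-\frac nd}=|\Omega|^{\frac qp}.
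\end{align*}
Thus $\fE$ is of restricted weak type at every point of an open segment of the scaling line. On that segment $p<q$, because $q>2+4/n\geq2+2/d$. The Marcinkiewicz interpolation theorem then gives the strong type at every point of the segment. Larger values of $p$ follow from H\"older's inequality, and the case $q=\infty$ is trivial. When $n=4$, the resulting range is exactly \eqref{conj}.
\end{proof}

\begin{remark}
The following heuristic suggests why the method stops at $2+4/n$. If $|\Omega|\approx1$ and $X$ is spread evenly through a ball of radius $R$, then $\fN_R\approx|X|^2/R$. At $\lambda=R^{-n/4}$, the term $R^{-d/2}\fN_R$ in Proposition \ref{proptt} is then as large as the left-hand side, and one is left with the $L^2$ bound $|X|\lesssim R\lambda^{-2}=\lambda^{-2-4/n}$. Reaching \eqref{conj} for $n\geq5$ would thus seem to require the oscillation of $K$.
\end{remark}

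\end{document}
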